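\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\M}{\mathcal{M}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Close}{Close}
\DeclareMathOperator{\Aut}{Aut}

\title{Blossoming trees and the entropy of high-genus maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 2019, Budzinski and Louf found the growth rate and the local limit of uniform triangulations of orientable surfaces whose genus is proportional to the size. We prove a large deviation principle for the whole local structure of high-genus triangulations, with arbitrary finite decorations, on orientable and on non-orientable surfaces. The rate is the entropy of a random blossoming tree, produced by an infinite version of the opening of Schaeffer and Lepoutre. It is the same on both kinds of surfaces, up to a factor $2$ per unit of Euler genus. In particular, every local model of statistical mechanics on these triangulations has a free energy, given by a variational principle.

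As consequences, we obtain the growth rate and the local limit of non-orientable triangulations, and those of simplicial triangulations of both kinds of surfaces. The latter answers a question of Budzinski and Louf.

\textbf{keywords:} maps, high genus, blossoming tree, large deviations, non-orientable surface, local limit.
\end{abstract}

\tableofcontents

\section{Introduction}

A \emph{triangulation} is a closed connected surface obtained by gluing $2n$ triangles along their sides. We call $n$ its \emph{size}. Its \emph{Euler genus} $h$ is twice the number of handles if the surface is orientable, and the number of cross-caps otherwise.

The enumeration of triangulations began with Tutte's census of the simplicial triangulations of the sphere \cite{Tutte}. Bender and Canfield counted maps on any fixed surface \cite{BC86}, and showed that in the orientable case the generating series are rational in a planar series \cite{BC91}. Lepoutre \cite{Lep} explained this by extending Schaeffer's opening \cite{Sch} to higher genus. One cuts the edges dual to a breadth-first search tree. What remains is a blossoming map with one face and the same genus, from which a planar closure restores the map.

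When the genus grows linearly with the size, generating series are of little help. The basic result in this regime proves a conjecture of Benjamini and Curien. For $0<u<1/4$, set
\[
\lambda(u)=\frac{u}{(1+8u)^{3/2}},\qquad
\ell(u)=\log\frac{1+\sqrt{1-4u}}{1-\sqrt{1-4u}},\qquad
A(u)=\frac{(1+8u)\sqrt{1-4u}}{6u}-\ell(u).
\]
The function $\vartheta=A/(A+\ell)$ is a decreasing bijection from $(0,1/4)$ to $(0,1)$.

\begin{thm}[Budzinski and Louf \cite{BL}]\label{thm:BL}
Let $h_n$ be even, with $h_n/n\to\vartheta(u)$. There are
\[h_n!\,A(u)^{-h_n}\lambda(u)^{-n}e^{o(n)}\]
rooted orientable triangulations of size $n$ and Euler genus $h_n$. A uniform one converges locally to the planar stochastic hyperbolic triangulation $\mathbb T_{\lambda(u)}$, which is a locally finite triangulation of the plane.
\end{thm}

The passage from the integral formula of \cite{BL} to this form is given in Remark~\ref{rem:closed}. The proof in \cite{BL} relies on the Goulden--Jackson recurrence, which is specific to undecorated orientable triangulations in which loops and multiple edges are allowed.

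The purpose of this paper is to describe the high-genus regime in a way that depends neither on the model nor on orientability. We work with the dual cubic maps, decorated by marks from a finite alphabet. We write $\M^1_{n,h}$ for the set of rooted orientable ones of size $n$ and Euler genus $h$, and $\M^2_{n,h}$ for the non-orientable ones. From now on, we fix $w\in\{1,2\}$, a number $\theta\in(0,1)$, and integers $h_n$ with $h_n/n\to\theta$, which are even if $w=1$.

The local structure of a map $m$ is the law $U(m)$ of $m$ seen from a uniform root. Its possible limits lie in a compact set $\PP^w_\theta$ of laws, where $\PP^2_\theta$ consists of the mirror-symmetric elements of $\PP^1_\theta$. Our main result counts the maps with any prescribed local structure. The terminology is defined in Section~\ref{sec:local}.

\begin{thm}\label{thm:main}
There is an upper semicontinuous function $\Sigma:\PP^1_\theta\to[-\infty,\infty)$, which depends neither on $w$ nor on the sequence $(h_n)$, such that for every $\mu\in\PP^w_\theta$,
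\[
\lim_{r\to0}\ \limsup_{n\to\infty}\ \frac1n\log
\frac{\#\{m\in\M^w_{n,h_n}:\dist(U(m),\mu)<r\}}{(wn)^{h_n}}=\Sigma(\mu),
\]
and the same holds with $\liminf$. It is a limit of entropies of blossoming trees, given by \eqref{eq:Psi} and \eqref{eq:Sigma}. If $\Sigma(\mu)>-\infty$, then $\mu$-almost every map is planar, and is either simply connected or two-ended.
\end{thm}

\begin{cor}\label{cor:free}
Let $H$ be a continuous function of a rooted marked map, for instance a function of a ball around the root. Then
\[
\lim_{n\to\infty}\frac1n\log\Bigg((wn)^{-h_n}\sum_{m\in\M^w_{n,h_n}}e^{\,n\int H\,dU(m)}\Bigg)
=\max_{\mu\in\PP^w_\theta}\Big(\Sigma(\mu)+\int H\,d\mu\Big).
\]
If $m$ is sampled proportionally to its weight, the probability that $U(m)$ lies outside a given neighborhood of the set of maximizers is exponentially small.
\end{cor}

This covers every finite-range interaction between finitely many spin values carried by the triangles, and every weighting of finitely many patterns. It also compares the two kinds of surfaces. The non-orientable partition function is at most $2^{h_n}e^{o(n)}$ times the orientable one, with equality exactly when some orientable maximizer is mirror-symmetric.

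Without interaction, we show that the maximizer is unique. This extends Theorem~\ref{thm:BL} to all surfaces, with exponential concentration.

\begin{thm}\label{thm:unif}
Take no marks, and let $\vartheta(u)=\theta$. Then
\[
|\M^w_{n,h_n}|=w^{h_n}\,h_n!\,A(u)^{-h_n}\lambda(u)^{-n}e^{o(n)}.
\]
For $m$ uniform in $\M^w_{n,h_n}$, the probability that $U(m)$ lies outside a given neighborhood of the law of the dual of $\mathbb T_{\lambda(u)}$ is exponentially small. In particular, uniform non-orientable triangulations converge locally to $\mathbb T_{\lambda(u)}$.
\end{thm}

A triangulation is \emph{simplicial} if it has no loop and no multiple edge. Budzinski and Louf asked whether their theorem extends to this class. Exponential concentration allows us to answer, and thus to carry Tutte's census to high genus.

\begin{thm}\label{thm:simp}
The number of rooted simplicial triangulations of size $n$ and Euler genus $h_n$, orientable if $w=1$ and non-orientable if $w=2$, is
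\[
w^{h_n}\,h_n!\ \inf_{0<u<1/4}\Big(A(u)^{-h_n}\big(u(1-u)^3\big)^{-n}\Big)\ e^{o(n)}.
\]
Let $u$ be the smallest solution of $\frac{1+8u}{1-u}\,\vartheta(u)=\theta$. A uniform such triangulation converges locally to $\mathbb T_{\lambda(u)}$, conditioned on its root triangle lying in no $2$-gon, with all maximal $2$-gons collapsed to edges.
\end{thm}

We now compare these results with earlier work. For sparse random graphs, whose local limits are trees, the analogue of Theorem~\ref{thm:main} is due to Bordenave and Caputo \cite{BoCa}. Their entropy is closely related to Bowen's $f$-invariant \cite{Bow}, and we use their colored configuration model in Section~\ref{subs:stars}. It does not apply to maps directly, because a map has a linear number of short cycles, namely its faces, and a random regluing destroys them. The opening removes this obstacle by storing the faces in the stems of a tree.

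Removing a one-ended dual forest from an infinite planar map is not a new idea. Angel, Hutchcroft, Nachmias and Ray \cite{AHNR} used it to prove that simply connected unimodular maps are limits of finite maps. Conley, Gaboriau, Marks and Tucker-Drob \cite{CGMT} used it to prove treeability, and we rely on one of their theorems. These works do not count the approximating maps. To count them, we need an opening that can be inverted up to a small exponential factor, and an exact control of the genus, since each unit of Euler genus is worth a factor $n$.

Our identification of the maximizer follows the characterizations of Markovian triangulations in \cite{Cur,BL,Bud}. The last of these papers also gives exponential bounds for pattern counts on the sphere. For recent results on the geometry of orientable high-genus triangulations, see \cite{LL,Lions}. Recurrences are known for non-orientable triangulations \cite{BCD} and for the Ising model \cite{BCL}, but we do not use them. Theorem~\ref{thm:main} uses no integrability at all, and Theorem~\ref{thm:BL} enters only in Sections~\ref{sec:unif} and~\ref{sec:simp}. We do not address subexponential factors, the values $\theta\in\{0,1\}$, or uniqueness of the maximizer for a general interaction.

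{\bf Organization of the paper:} Section~\ref{sec:local} sets up maps and their local structure. Section~\ref{sec:open} defines the opening of an infinite random map and transfers it to finite maps. Section~\ref{sec:enum} counts blossoming maps and proves Theorem~\ref{thm:main}. Sections~\ref{sec:unif} and~\ref{sec:simp} prove Theorems~\ref{thm:unif} and~\ref{thm:simp}.

{\bf Notation:} The constants in $O(\eps)$ are absolute. We write $o_\eps$ for a quantity that depends only on $\eps$, $\theta$ and the alphabet, and tends to $0$ with $\eps$. For instance, a set of size $12n$ has at most $e^{o_\eps n}$ subsets of size $O(\eps n)$.

\section{Local structure in high genus}\label{sec:local}

\subsection{Maps}

All our maps are cubic, and they may have dangling half-edges.

\begin{defn}[map, stem]
A \emph{map} is a finite or countable set of \emph{flags}, each carrying a mark from a fixed finite alphabet, with permutations $\sigma,\alpha,\iota$ such that
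\[\sigma^3=\alpha^2=\iota^2=(\sigma\iota)^2=(\iota\alpha)^2=1.\]
We require that the orbits of $\langle\sigma,\iota\rangle$, called \emph{vertices}, have size $6$, and that $\iota\alpha$ has no fixed point. An orbit of $\langle\alpha,\iota\rangle$ is an \emph{edge} if it has size $4$, and a \emph{stem} if it has size $2$. The \emph{faces} are the orbits of $\langle\sigma\iota,\iota\alpha\rangle$. A map without stems is \emph{closed}.
\end{defn}

A flag is a half-edge with a local orientation. The permutation $\sigma$ turns around the vertex, $\alpha$ moves to the other end of the edge, and $\iota$ reverses the orientation. The \emph{degree} $\deg(x)$ of the face of a flag $x$ is the length of its orbit under $\sigma\alpha$. To \emph{cut} an edge is to replace it by two stems.

Maps may be disconnected. The Euler genus of a finite map with $V$ vertices, $E$ edges, $F$ faces and $c$ components is given by $V-E+F=2c-h$. Cutting an edge never increases it. Cutting an edge between two distinct faces merges them, and changes neither $h$ nor $c$.

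\begin{defn}[orientation, admissible flag]
An \emph{orientation} is a set of flags that is stable under $\sigma$ and $\alpha$ and contains exactly one flag of each pair $\{x,\iota x\}$. When $w=1$, finite maps come with an orientation, whose flags are called \emph{admissible}. When $w=2$, all flags are admissible.
\end{defn}

A map with $2n$ vertices has size $n$ and $6wn$ admissible flags. The maps of $\M^w_{n,h}$ are closed, connected, and rooted at an admissible flag. We count a set $\mathcal S$ of unrooted maps of size $n$ by $\|\mathcal S\|=\sum_{m\in\mathcal S}1/|\Aut(m)|$. This is the number of these maps with labeled admissible flags, divided by $(6wn)!$. For connected maps it differs from the rooted count by the factor $6wn$, which we ignore.

\begin{lem}\label{lem:fill}
There is $c_0>0$ such that $|\M^w_{n,h}|\ge(c_0h)^h$ whenever $n\ge h\ge3$, with $h$ even if $w=1$.
\end{lem}

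\begin{proof}
By \cite{WL}, there are $2(6g-3)!/(12^g\,g!\,(3g-2)!)$ rooted orientable cubic maps of genus $g$ with one face, and they have size $2g-1$. Take $g=h/2$ if $w=1$, and $g=\lfloor (h-1)/2\rfloor$ if $w=2$. Subdividing the root edge, and joining the new vertex to a vertex that carries a loop, increases the size by $1$ injectively. Do this $h-2g$ times with a twisted loop, then with untwisted loops until the size is $n$. Stirling's formula gives the bound.
\end{proof}

\begin{defn}[pattern, hole, simply connected map]
A \emph{pattern} is a finite connected rooted map with at least one stem. Its \emph{holes} are its faces that contain stems. It \emph{occurs} at a flag $x$ of a map $M$ if it is the component of $x$ after some edges of $M$ are cut.

A map is \emph{planar} if all patterns occurring in it have Euler genus $0$. In that case the part of $M$ outside an occurrence is distributed among the holes, and a hole is \emph{infinite} if it receives infinitely many vertices. An infinite connected planar map is \emph{simply connected} if every occurrence of a pattern has exactly one infinite hole.
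\end{defn}

We call a map \emph{two-ended}, or a \emph{tree}, if its underlying graph is.

\subsection{Laws of rooted maps}

Let $\X$ be the set of connected maps rooted at a flag, up to isomorphism. Two such maps are close if they agree on a large ball around the root. The space $\X$ is compact, and so is the space of probability measures on it, whose weak topology we metrize by $\dist$.

\begin{defn}[local structure]
For a finite map $m$, we let $U(m)$ be the law of the component of a uniform admissible flag, rooted at this flag. For a law $\mu$ on $\X$, we set
\[\theta(\mu)=1-6\int\frac{d\mu}{\deg(\mathrm{root})},\]
and we let $\bar\mu$ be the law obtained by applying $\iota$ to the root. Finally, $\PP^1_\theta=\{\mu:\theta(\mu)=\theta\}$ and $\PP^2_\theta=\{\mu\in\PP^1_\theta:\bar\mu=\mu\}$.
\end{defn}

The ratios $F/n$ and $c/n$ are continuous functions of $U(m)$: they are the integrals of $6/\deg$ and of $2$ divided by the number of vertices. For $m\in\M^w_{n,h}$, Euler's formula gives $\theta(U(m))=(h-2)/n$. Hence the limit points of $U(m)$, for $m\in\M^w_{n,h_n}$, belong to $\PP^w_\theta$. They are also \emph{proper}, which means that they are carried by infinite closed maps, and are invariant when $\sigma$ or $\alpha$ is applied to the root.

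If $\mu$ is proper, then $(\mu+\bar\mu)/2$ is unimodular: it satisfies the mass transport principle \cite{AL}. All mass transport arguments below take place under this law, which dominates $\mu/2$.

Give independent uniform labels in $[0,1]$ to the flags. A \emph{factor} is a decoration of the map that is a measurable function of the labeled map, is invariant under isomorphisms, and does not depend on the root. In particular it uses no orientation.

We need the following theorem. It applies to graphs built as factors, because the rooted labeled maps form a standard probability space on which rerooting preserves the measure.

\begin{thm}[Conley, Gaboriau, Marks and Tucker-Drob \cite{CGMT}]\label{thm:CGMT}
Let $G$ be a locally finite measure-preserving Borel graph on a standard probability space. If almost all its components are infinite and not two-ended, then outside a null set $G$ has a Borel spanning forest in which every tree has exactly one end.
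\end{thm}

\section{Closing and opening infinite maps}\label{sec:open}

\subsection{Blossoming maps without orientation}

The usual distinction between buds and leaves depends on an orientation. We replace it by arrows.

\begin{defn}[blossoming map]
A \emph{blossoming map} is a map in which some stems carry an \emph{arrow}, which is one of their two flags, and in which some flags are \emph{tagged}.
\end{defn}

Tags will only serve to break symmetries. Arrows and tags are treated as additional marks in the definition of $U$.

\begin{defn}[closure]
Go along a face by applying $\sigma\iota$ and $\iota\alpha$ alternately. At each stem with an arrow, write an opening parenthesis if the arrow is the second flag visited, and a closing parenthesis otherwise. Match the parentheses as usual, cyclically if the face is finite. To \emph{close} a matched pair with arrows $x,y$ is to merge the two stems into an edge with $\iota\alpha x=y$. The map $\Close(b)$ is obtained from $b$ by closing all matched pairs and erasing all arrows.
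\end{defn}

The matching does not depend on the direction of the tour. It is non-crossing, so closing any set of matched pairs preserves the components and the Euler genus.

Conversely, consider a rooted forest in the dual of a map, in which every non-root face has finitely many descendants. Cut the edge between each non-root face and its parent, and put the two arrows on the side of the child. The contour between these two arrows is the contour of the descendants, so the closure restores the map. We call this operation \emph{opening along the forest}.

Its first use is to bound the cost of forgetting how a few stems were paired.

\begin{lem}\label{lem:glue}
Let $b$ be a map of size $n$ with $2k$ stems, $c$ components and Euler genus $h(b)$. There are at most $192^k\,n^{\,h-h(b)+c}$ ways to merge its stems in pairs into a connected closed map of Euler genus $h$.
\end{lem}

\begin{proof}
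Let $m$ be such a map. Cut its $k$ new edges one at a time, as long as one of them separates two distinct faces. We obtain a connected map $m_1$ of Euler genus $h$, with $j\le k$ new edges left. The four flags of each of them lie in one face, so every face of $m_1$ is a union of faces of $b$.

Consider the bipartite graph whose nodes are the components of $b$ and the faces of $m_1$, and whose edges are the faces of $b$. It is connected because $m_1$ is. Hence $F(b)\ge c+F(m_1)-1$, and Euler's formula gives
\[j=F(m_1)-F(b)+h-h(b)+2c-2\le h-h(b)+c-1.\]
To specify $m_1$, we choose $2j$ stems and a pairing of them with twists. There are at most $4^k$ sets of stems, and at most $2^j(2j-1)!!\le 12^kn^j$ pairings. The edges that we cut form a dual forest of $m$. So $m$ is a closure of $m_1$, for one of at most $4^k$ choices of arrows.
\end{proof}

\subsection{Opening a random infinite map}\label{subs:open}

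We fix a proper law $\mu$, a map $M$ with this law, and $\eps>0$. Lepoutre's opening explores the dual from the root face. Here the root must play no role, so we first create faces from which the exploration can start.

\begin{lem}\label{lem:cut}
There is a factor set $D$ of edges, containing the root edge with probability at most $\eps$, such that the map $M\setminus D$ obtained by cutting them almost surely has the following properties.
\begin{enumerate}
\item If $M$ is two-ended, all its components are finite.
\item Otherwise, every component has an infinite face, and every stem lies in an infinite face.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $M$ is two-ended. Let $K$ be the least size of a connected set of vertices that separates the two ends. Such sets of size $K$ occur arbitrarily far toward both ends. Indeed, we could otherwise select a finite non-empty set of vertices in an invariant way, which mass transport forbids. Select each of these sets independently with a probability $p(K)>0$, and let $D$ consist of the edges incident to the selected sets. The components are then finite, and $p(K)$ can be chosen so that each edge is cut with probability at most $\eps$.

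If $M$ is not two-ended and has an infinite face, take $D=\emptyset$.

In the remaining case, the dual graph is locally finite and has the same ends as $M$. Represent each face by its flag of least label, and apply Theorem~\ref{thm:CGMT} to the dual. Each edge of the resulting forest has a finite side. Let $D$ be the set of those whose finite side has more than $L$ faces. The probability that the root edge is in $D$ tends to $0$ as $L\to\infty$. Moreover, $D$ is a non-empty union of infinite dual trees.

Cutting a finite dual tree merges all its faces into one. Applying this to arbitrarily large subtrees, we see that no finite face of $M\setminus D$ contains a stem. Since $M$ is connected, each component of $M\setminus D$ contains a stem, and therefore an infinite face.
\end{proof}

The \emph{opening algorithm} treats each component $M'$ of $M\setminus D$ as follows.
\begin{enumerate}
\item If $M'$ is finite, tag its flag of least label, and call the face of this flag a \emph{source}. If $M'$ is infinite, tag each flag independently with probability $\eps$, and call all infinite faces sources.
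\item Order the flags of $M'$, using a fixed Borel linear order on rooted tagged maps.
\item In each face that is not a source, take the first flag whose edge leads to a face closer to the sources in the dual. Declare that face to be its parent, through that edge.
\item Open $M'$ along this forest.
\end{enumerate}
Step 2 makes sense because the tagged map almost surely has no non-trivial automorphism. Indeed, $M'$ has countably many automorphisms, and a non-trivial one moves every flag.

Step 4 requires that non-source faces have finitely many descendants. Let each flag of such a face send a unit of mass to the flag chosen in Step 3 by its last non-source ancestor. The expected mass received is at most $1$, so the mass received is almost surely finite.

The whole construction is a factor. We denote by $T$ the component of the root in the result, and by $\nu_\eps$ its law. This law is invariant under rerooting by $\sigma$ and $\alpha$. It does not depend on $w$, and it is mirror-symmetric if $\mu$ is.

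\begin{lem}\label{lem:T}
The blossoming map $T$ has the following properties.
\begin{enumerate}
\item All its arrows are matched, and $\Close(T)$ is the tagged component of the root in $M\setminus D$. The arrows are a measurable function of $\Close(T)$.
\item Either $T$ is finite with one face, or all its faces are infinite.
\item The root vertex has a tag or a stem without arrow with probability $O(\eps)$. Moreover,
\[\int\frac{d\nu_\eps}{\deg}=O(\eps),\qquad 3\,\nu_\eps(\text{the root is in an edge})-2=\theta(\mu)+O(\eps).\]
\end{enumerate}
\end{lem}

\begin{proof}
The two stems of an opened edge are joined by a finite contour, so opening disconnects nothing. Every face is merged into a source, and Steps 2 to 4 use only the tagged map. This gives the first two points.

For the third, we use mass transport and measure densities per pair of vertices. The edges of $M$ have density $3$, and its finite faces have density $1-\theta(\mu)$. The set $D$ has density $O(\eps)$. So do the finite components of $M\setminus D$, since each contains a stem. The same then holds for the tags and for the finite faces of $T$. The faces of $M$ and of $M\setminus D$ differ only where they meet $D$. Hence the opened edges, one for each non-source face, have density $1-\theta(\mu)+O(\eps)$. The remaining edges have density $2+\theta(\mu)+O(\eps)$.
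\end{proof}

\subsection{Opening a finite map}

\begin{lem}\label{lem:finite}
For each $\delta>0$ there is $r>0$ with the following property. If $n$ is large, every $m\in\M^w_{n,h_n}$ with $\dist(U(m),\mu)<r$ can be turned, by cutting edges and adding arrows and tags, into a blossoming map $b$ such that:
\begin{enumerate}
\item $\dist(U(b),\nu_\eps)<\delta$;
\item each component of $b$ has one face;
\item all but $O(\eps n)$ of the cut edges are restored by the closure of $b$.
\end{enumerate}
\end{lem}

\begin{proof}
It suffices to treat a sequence of maps with $n\to\infty$ and $U(m)\to\mu$. Regard the cuts, arrows and tags as a decoration of the flags of $M$. This decoration is a factor with finitely many values. So, up to an arbitrarily small error probability, its value at a flag is a function of a labeled ball of fixed radius.

Apply this function on $m$, with independent labels. The expected frequency of a decorated ball depends continuously on $U(m)$, and its variance is $O(1/n)$. By a diagonal argument, we can decorate the maps $m$ so that their local structure converges to the law of the decorated map $M$. Erase the $o(n)$ inconsistent decorations and perform the cuts. We get blossoming maps $b$ with $U(b)\to\nu_\eps$.

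By Lemma~\ref{lem:T}(2), the numbers of faces and of components of $b$ differ by $o(n)$. Cutting $o(n)$ more edges, each between two distinct faces, gives the second point and does not change the limits. Finally, when a cut edge is restored by the closure, this can be checked in a finite ball. In the limit it happens for all cut edges outside $D$, which gives the third point.
\end{proof}

\section{Enumeration and entropy}\label{sec:enum}

\subsection{Reducing a blossoming map to its stars}\label{subs:stars}

This subsection adapts the colored configuration model of \cite{BoCa}. For a flag $x$ of a blossoming map, let $t_0(x)$ be empty. Let $t_{j+1}(x)$ record the decorations of the six flags of its vertex, read from $x$, and, for $i=1,2$, either $t_j(\alpha\sigma^ix)$ or the fact that $\sigma^ix$ is in a stem. Fix $R\ge1$.

\begin{defn}[color, star]
The \emph{color} of a flag $x$ lying in an edge is the pair $(t_R(x),t_R(\alpha x))$. The \emph{star} of a flag $x$ consists of the decorations of its vertex, read from $x$, and the colors of those among $x,\sigma x,\sigma^2x$ that lie in edges.
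\end{defn}

The star of $x$ determines the stars of $\sigma x$ and $\iota x$. It also determines the neighborhood of radius $R$ of $x$, when this neighborhood is a tree.

Let $\pi$ be a probability distribution on the finite set of stars. Let $q(a)$ be the probability that the flag lies in an edge and has color $a$. We set
\begin{equation}\label{eq:Psi}
\Psi_R(\pi)=3\sum_a q(a)\log\frac{6q(a)}{e}-2\sum_s\pi(s)\log\frac{6\pi(s)}{e}.
\end{equation}
We call $\pi$ \emph{balanced} if it is invariant under $\sigma$, and also under $\iota$ when $w=2$, and if $q$ is invariant under the exchange of the two entries of a color. The distribution of the stars of the admissible flags of a finite map is balanced.

\begin{lem}\label{lem:stars}
Let $\mathcal B$ be the set of blossoming maps of size $n$ with star distribution $\pi$. They have $E=3n\sum_aq(a)$ edges, and
\[\|\mathcal B\|\le(wn)^{E-2n}\,e^{\,n\Psi_R(\pi)+O(\log n)},\]
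uniformly in $\pi$ for fixed $R$. If $\pi$ is a fixed rational balanced distribution, equality holds along the multiples $n$ of a suitable integer. In that case, for large $n$, at least half of $\|\mathcal B\|$ comes from maps in which all but $\sqrt n$ of the neighborhoods of radius $R$ are trees.
\end{lem}

\begin{proof}
Take $2n$ isolated vertices bearing stars with frequencies $\pi$. Join them so that $\alpha$ sends each color $(t,t')$ to $(t',t)$, respecting the orientation if $w=1$. By induction on $j\le R$, the actual value of $t_j(x)$ is the truncation of the first entry of the color assigned to $x$. So the actual stars are the assigned ones, and this construction produces exactly the maps of $\mathcal B$.

Consider an unrooted star with $z$ symmetries, borne by $N$ vertices. It contributes $1/(z^NN!)$ to $\|\mathcal B\|$. It has $3w/z$ rooted versions $s$, each of which satisfies $6wn\,\pi(s)=zN$. By Stirling's formula, the vertices contribute
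\[\prod_s\big(6wn\,\pi(s)/e\big)^{-2n\pi(s)}\,e^{O(\log n)}.\]

Now consider an orbit of colors under exchange, and also under $\iota$ if $w=2$. Each of its colors $a$ is borne by $N=6wn\,q(a)$ admissible flags. For $w=1$, these flags can be joined in $N!$ or $(N-1)!!$ ways, according as the orbit has size $2$ or $1$. For $w=2$, the number of ways is $N!$ if the orbit has size $4$. It is $(N-1)!!$ or $2^{N/2}(N/2)!$ if the orbit has size $2$, and $2^{N/4}(N/2-1)!!$ if it has size $1$. In every case this is $(N/e)^{N/2w}$ per color, up to a polynomial factor. So the edges contribute
\[\prod_a\big(6wn\,q(a)/e\big)^{3nq(a)}\,e^{O(\log n)}.\]
The product is the announced quantity. Apart from balance, the only conditions for the construction to exist are divisibility conditions.

For the last statement, explore a neighborhood in a uniform joining. Each new partner is uniform among a linear number of flags, so a cycle appears with probability $O(1/n)$. Markov's inequality concludes.
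\end{proof}

\begin{defn}[entropy of a blossoming law]
If a law $\nu$ on rooted blossoming maps is carried by trees, we set $\Psi(\nu)=\inf_R\Psi_R(\pi_R)$, where $\pi_R$ is the law of the star of the root. Otherwise we set $\Psi(\nu)=-\infty$.
\end{defn}

Note that $\Psi$ is bounded above in terms of the alphabet only. For $\mu\in\PP^1_\theta$, we set $\Sigma(\mu)=-\infty$ if $\mu$ is not proper, and otherwise
\begin{equation}\label{eq:Sigma}
\Sigma(\mu)=\lim_{\eps\to0}\Psi(\nu_\eps).
\end{equation}
The existence of this limit is part of what we prove. Write $N_n(\mu,r)$ for the fraction whose logarithm appears in Theorem~\ref{thm:main}. In the next two propositions, $\mu\in\PP^w_\theta$ is proper and $\eps$ is small.

\begin{prop}\label{prop:up}
We have $\lim_{r\to0}\limsup_n\frac1n\log N_n(\mu,r)\le\Psi(\nu_\eps)+o_\eps$.
\end{prop}

\begin{prop}\label{prop:low}
For some $r=o_\eps$, we have $\liminf_n\frac1n\log N_n(\mu,r)\ge\Psi(\nu_\eps)-o_\eps$.
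\end{prop}

We first deduce the main results, and then prove the two propositions.

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:free}]
If $\mu$ is not proper, then $N_n(\mu,r)=0$ for $r$ small and $n$ large. Suppose that $\mu$ is proper. By the propositions, the upper limit in the theorem is at most $\liminf_{\eps\to0}\Psi(\nu_\eps)$, and the lower limit is at least $\limsup_{\eps\to0}\Psi(\nu_\eps)$. So the limit \eqref{eq:Sigma} exists and equals both. It depends neither on $w$ nor on $(h_n)$, because $\nu_\eps$ does not. It is upper semicontinuous, as a limit over shrinking open balls.

On a compact space, these local estimates give a large deviation principle, and the corollary follows from Varadhan's lemma \cite[Theorems 4.1.11 and 4.3.1]{DZ}. The maximum is finite by Lemma~\ref{lem:fill}.

Suppose now that $\Sigma(\mu)>-\infty$. Then $T$ is almost surely a tree, for all small $\eps$. Let $P$ be a pattern that occurs at the root of $M$. Outside an event whose probability tends to $0$ with $\eps$, it also occurs in $\Close(T)$. Take a finite subtree of $T$ that contains the vertices of $P$, and the contour enclosed by each opened edge of $P$. Close these edges, and all the pairs nested in them. We obtain a planar pattern $Q$ that contains $P$. So $M$ is planar.

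All faces of $Q$ but one are finite faces of $M\setminus D$. If $M$ is not two-ended, these faces contain no stem, by Lemma~\ref{lem:cut}. The rest of $M$ is then attached in a single face of $Q$, which lies in a single face of $P$. So $P$ has only one infinite hole.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:up}}

Open each map $m$ into a blossoming map $b$ by Lemma~\ref{lem:finite}. Let $b$ have $E$ edges and $c$ components. Since each component has one face,
\[E-2n=h(b)-c\le h_n.\]
To recover $m$ from $b$, we specify the $O(\eps n)$ stems that the closure does not restore, close the others, and apply Lemma~\ref{lem:glue}. Thus each labeled $b$ comes from at most
\begin{equation}\label{eq:fiber}
n^{\,h_n-(E-2n)}\,e^{o_\eps n}
\end{equation}
labeled maps $m$.

Suppose first that $\nu_\eps$ is carried by trees, and fix $R$. There are polynomially many possible star distributions $\pi$ for $b$. If $\delta$ is small, they all satisfy $\Psi_R(\pi)\le\Psi_R(\pi_R)+\eps$. Multiplying \eqref{eq:fiber} by the bound of Lemma~\ref{lem:stars}, we find at most $(wn)^{h_n}e^{n(\Psi_R(\pi_R)+o_\eps)}$ maps. It remains to take the infimum over $R$.

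Suppose now that $T$ has a cycle with positive probability. There are then $\gamma>0$ and $L$ such that, if $\delta$ is small, $b$ has $\lceil\gamma n\rceil$ vertex-disjoint cycles of length at most $L$. Cut one edge in each. Choosing stems, decorations and a pairing on $2n$ labeled vertices shows that the resulting maps have weighted count at most $C^nn^{E-\gamma n-2n}$, for a constant $C$. The two stems of each cut edge are at distance at most $L$, so $b$ is recovered in at most $C_L^n$ ways. By \eqref{eq:fiber}, the number of maps $m$ is at most $n^{h_n-\gamma n}e^{O(n)}$, and the limit is $-\infty$. \qed

\subsection{Proof of Proposition~\ref{prop:low}}

We may assume that $\Psi(\nu_\eps)>-\infty$, so that $\nu_\eps$ is carried by trees. We build many blossoming maps, close them, and then adjust their size and genus.

\paragraph{Blossoming maps.}
Let $\delta>0$ be small, to be chosen in terms of $\nu_\eps$. The distribution $\pi_R$ is balanced. When $w=2$, this is where the symmetry of $\mu$ is used. Balance is a system of linear equations with integer coefficients, so $\pi_R$ can be approximated by rational balanced distributions with the same support.

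Take $R$ large and such an approximation. Lemma~\ref{lem:stars} provides a size $n'=(1-\sqrt\eps)n+O(1)$ and a set $\mathcal B$ of blossoming maps of size $n'$, all with the same number $E$ of edges, such that $\dist(U(b),\nu_\eps)<\delta$ for $b\in\mathcal B$, and
\[\|\mathcal B\|\ge(wn')^{E-2n'}e^{\,n'(\Psi(\nu_\eps)-\eps)}.\]
By Lemma~\ref{lem:T}(3), if $\delta$ is small, then $E-2n'=\theta n'+O(\eps n)$, and each $b\in\mathcal B$ has $O(\eps n)$ faces and $O(\eps n)$ tags. Since $\Psi$ is bounded above, we get
\begin{equation}\label{eq:B}
\|\mathcal B\|\ge w^{h_n}\,n^{E-2n'}\,e^{\,n(\Psi(\nu_\eps)-o_\eps)}.
\end{equation}

\paragraph{Closure.}
Let $m'$ be $\Close(b)$ without its tags, and let $\mathcal S$ be the set of these maps. By Lemma~\ref{lem:T}(1), the closure is continuous at $\nu_\eps$-almost every point. So if $\delta$ is small, $U(m')$ is close to the law of the root component of $M\setminus D$. In particular, $m'$ has $O(\eps n)$ stems and $\dist(U(m'),\mu)\le o_\eps$.

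We claim that $\|\mathcal S\|\ge\|\mathcal B\|e^{-o_\eps n}$. By Lemma~\ref{lem:T}(1), some function of a ball of fixed radius in $\Close(T)$ gives the arrows of the root vertex with probability at least $1-\eps$. If $\delta$ is small, the same function applied to $\Close(b)$ is right at all but $O(\eps n)$ vertices. To recover $b$ from $m'$, it is therefore enough to give the tags and the errors of this function, and then to cut the edges that carry arrows. This proves the claim.

If $b$ has $c$ components and $F$ faces, then $c\le F=O(\eps n)$. The map $m'$ has $c$ components, and its Euler genus is $h'=E-2n'+2c-F$. Hence
\begin{equation}\label{eq:h}
h'\le E-2n'+c\qquad\text{and}\qquad h'=\theta n'+O(\eps n).
\end{equation}

\paragraph{Size and genus.}
Root the components of $m'$ and order them. This yields at least $c!/|\Aut(m')|$ distinct sequences, and $c!\ge n^ce^{-o_\eps n}$. Append to the sequence a map of $\M^w_{n'',h''}$, where $h''=h_n-h'$ and $n''$ is chosen below.

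Insert a new vertex on the root half-edge of each of these $c+1$ maps. Join the new vertices, in order, to the vertices of a new path. Close each remaining stem by a new vertex that carries an untwisted loop. If $w=1$, do all this consistently with the orientations. We have added $O(\eps n)$ vertices, and an even number of them. We choose $n''$ so that the total size is $n$, and we root the result at the beginning of the path.

Euler genus is additive over bridges, so the result $m$ belongs to $\M^w_{n,h_n}$. We have $n''=\sqrt\eps\,n+O(\eps n)$ and $h''=\theta\sqrt\eps\,n+O(\eps n)$. Since $0<\theta<1$, Lemma~\ref{lem:fill} applies when $\eps$ is small. It gives at least $n^{h''}e^{-o_\eps n}$ choices for the appended map.

The maps $m$ and $m'$ differ at $O(\sqrt\eps\,n)$ vertices, so $\dist(U(m),\mu)\le o_\eps$. Given $m$, the sequence is recovered from the set of added vertices and the $c+1$ root flags, for which there are at most $e^{o_\eps n}$ choices. By \eqref{eq:h}, the number of maps obtained is at least
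\[e^{-o_\eps n}\sum_{m'\in\mathcal S}\frac{n^{\,c+h_n-h'}}{|\Aut(m')|}\ \ge\ e^{-o_\eps n}\,n^{\,h_n-(E-2n')}\,\|\mathcal S\|.\]
With \eqref{eq:B} and the claim, this is at least $(wn)^{h_n}e^{n(\Psi(\nu_\eps)-o_\eps)}$. \qed

\section{Uniform triangulations of any surface}\label{sec:unif}

From now on the alphabet has one letter. In this section, $\vartheta(u)=\theta$ and $\lambda=\lambda(u)$. Note that $\lambda<\lambda_c=1/(12\sqrt3)$.

\begin{rem}\label{rem:closed}
Differentiation gives $d(\lambda A)/d\lambda=-\ell$, that is, $d\log A/d\log\lambda=-1/\vartheta$. Since $\vartheta$ decreases, the function $-h\log A-n\log\lambda$ is convex in $\log\lambda$, and is minimal when $\vartheta=h/n$. At fixed $h$, the derivative of this minimum with respect to $n$ is $-\log\lambda$. The logarithm of the estimate in \cite[Theorem~3]{BL} has the same derivative, and both estimates have the growth $n^h(6/e)^n$ in the limit $h/n\to1$. So they coincide.
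\end{rem}

Let $\mu$ be a maximizer of $\Sigma$ on $\PP^1_\theta$. We write $\mu(P)$ for the probability that a pattern $P$ occurs at the root, and $v(P)$ for its number of vertices.

\begin{lem}\label{lem:switch}
Let $P$ and $P'$ be planar patterns whose holes have the same numbers of stems. Then
\[\mu(P')=\lambda^{\Delta}\mu(P),\qquad\text{where }\Delta=\big(v(P')-v(P)\big)/2.\]
\end{lem}

\begin{proof}
Orient both patterns by their roots, and fix a bijection between their stems that respects the holes and their cyclic orders. Replacing an occurrence of $P$ by $P'$ then preserves the oriented surface, and adds $\Delta$ to the size. By symmetry, it is enough to prove that $\mu(P')\ge\lambda^\Delta\mu(P)$ when $\mu(P)>0$.

Take $w=1$, a small $\gamma>0$, and $k=\lfloor\gamma n\rfloor$. Since $\mu$ is a maximizer, there are $|\M^1_{n,h_n}|e^{o(n)}$ maps in which the frequencies of $P$ and $P'$ are within $\gamma$ of $\mu(P)$ and $\mu(P')$. In each of them, we can choose a list of $k$ disjoint occurrences of $P$ in at least $\big(6n(\mu(P)-O(\gamma))\big)^k$ ways. Replace these occurrences by $P'$. The new map has at most $6n(\mu(P')+O(\gamma))$ occurrences of $P'$, and the operation can be undone given the list. Hence
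\[\frac{|\M^1_{n+\Delta k,h_n}|}{|\M^1_{n,h_n}|}\ge\left(\frac{\mu(P)-O(\gamma)}{\mu(P')+O(\gamma)}\right)^ke^{o(n)}.\]
By Theorem~\ref{thm:BL} and Remark~\ref{rem:closed}, the $k$-th root of the left side tends to $\lambda^{-\Delta}$ when $n\to\infty$ and then $\gamma\to0$.
\end{proof}

\begin{lem}\label{lem:unique}
The function $\Sigma$ has a unique maximizer on $\PP^1_\theta$.
\end{lem}

\begin{proof}
A maximizer $\mu$ exists by compactness, and it is carried by planar maps. We first exclude two-ended maps. By Lemma~\ref{lem:switch}, a planar pattern with $v$ vertices and at most $K$ stems has probability at most $C_K\lambda^{v/2}$. There are $\lambda_c^{-n}e^{o(n)}$ rooted planar cubic maps of size $n$ \cite{Kri}. Closing stems with loops, we see that there are at most $\lambda_c^{-v/2}e^{o(v)}$ such patterns. By the Borel--Cantelli lemma, for every $K$ only finitely many of them occur at the root. But in a two-ended map, the separating sets in the proof of Lemma~\ref{lem:cut} delimit arbitrarily large patterns with a bounded number of stems. So Theorem~\ref{thm:main} shows that $\mu$ is carried by simply connected maps.

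By Lemma~\ref{lem:switch}, there are numbers $c_p$ such that $\mu(P)=c_p\lambda^{v(P)/2}$ for every planar pattern $P$ with one hole and $p$ stems. A single vertex always occurs, so $c_3=\lambda^{-1/2}$.

Given an occurrence of $P$, follow one of its stems. It leads either to a new vertex or to another stem of $P$. In the second case, by planarity, it splits the hole in two. One part is an infinite hole and the other has a finite planar filling. Let $W_i$ be the sum of $\lambda^{v/2}$ over the finite planar fillings of a hole with $i$ stems, where $v$ counts the added vertices and $W_0=1$. All these outcomes are disjoint occurrences of patterns with one hole. Therefore
\[c_p=\sqrt\lambda\,c_{p+1}+2\sum_{i=1}^{p-2}c_i\,W_{p-2-i}\qquad(p\ge1).\]
The cases $p=2$ and $p=1$ give $c_2=1$ and $c_1=\sqrt\lambda$. The other cases determine all the $c_p$ from $\lambda$. Repeating this step, always with a stem closest to the root, reveals any given ball in finitely many steps. So the numbers $c_p$ determine $\mu$.
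\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unif}]
Let $\mu$ be the unique maximizer. Reversing the orientation is a bijection of $\M^1_{n,h_n}$, so $\bar\mu$ is also a maximizer. Hence $\bar\mu=\mu$, and $\mu$ is the unique maximizer on $\PP^2_\theta$ as well. Corollary~\ref{cor:free} with $H=0$ now gives, for both values of $w$,
\[|\M^w_{n,h_n}|=(wn)^{h_n}e^{n\Sigma(\mu)+o(n)},\]
together with the exponential concentration of $U(m)$ at $\mu$.

The law of a uniform rooted map $m$ is the expectation of $U(m)$, so it converges to $\mu$. Comparing with Theorem~\ref{thm:BL} for $w=1$ gives the value of $\Sigma(\mu)$, and shows that $\mu$ is the law of the dual of $\mathbb T_\lambda$. All faces are finite under $\mu$. So the local convergence of the cubic maps implies that of the triangulations.
\end{proof}

\section{Simplicial triangulations}\label{sec:simp}

We use the classical substitution of $2$-gons into edges. A \emph{bubble} is a planar pattern with one hole and two stems, that is, the dual of a triangulated $2$-gon. To \emph{inflate} a map is to insert a bubble into some of its edges. This does not change the surface. Give a bubble with $v$ vertices the weight $\lambda(u)^{v/2}$. The total weight of the possible insertions into an edge, including the empty one, is $Z=(1-u)\sqrt{1+8u}$ \cite{Kri}. We set
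\[y(u)=\lambda Z^3=u(1-u)^3,\qquad \zeta(u)=\frac{d\log y}{d\log\lambda}=\frac{1+8u}{1-u}.\]
The \emph{random inflation} of a map of size $n$ treats its $3n$ edges independently, with probabilities proportional to the weights. A given outcome of size $N$ has probability $\lambda^N/y^n$. By the law of large numbers, $N=\zeta n+o(n)$ with high probability.

We call a cubic map simplicial if its dual is, and we let $S(n,h)$ be the number of simplicial maps in $\M^w_{n,h}$. Subdividing the root triangle into three shows that $S(n,h)\le S(n+1,h)$.

\begin{lem}\label{lem:inj}
In an inflation of a simplicial map of Euler genus $h\ge3$, the vertices that belong to a bubble are exactly the inserted ones. In particular, inflation is injective on these maps.
\end{lem}

\begin{proof}
An edge cut of a simplicial cubic map is dual to a non-empty simple graph with even degrees, so it has at least three edges. A bubble that contains one original vertex therefore contains all of them. It then contains a subdivision of the original map with at most one edge removed. This has Euler genus at least $h-2>0$, which contradicts planarity.
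\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simp}]
Write $h=h_n$. Since Theorem~\ref{thm:unif} holds for all sequences, it holds uniformly when the ratio of genus to size stays in a compact subset of $(0,1)$.

\emph{Upper bound.} Let $u'\in(0,1/4)$, and let $n'=O(h)$ with $n'\ge h-1$. Apply the random inflation with parameter $u'$ to the simplicial maps of size $n'$. By Lemma~\ref{lem:inj}, Theorem~\ref{thm:unif} and Remark~\ref{rem:closed},
\begin{equation}\label{eq:S}
S(n',h)\,y(u')^{n'}\le2\sum_{N=\zeta(u')n'+o(h)}|\M^w_{N,h}|\,\lambda(u')^N\le h!\,\big(w/A(u')\big)^he^{o(h)}.
\end{equation}

\emph{Lower bound.} The function $\zeta\vartheta$ goes continuously from $1$ to $0$ on $(0,1/4)$. So the number $u$ in the theorem exists, and $\zeta(u_1)\vartheta(u_1)>\theta$ for $u_1<u$. Fix such a $u_1$, and let $h/N\to\vartheta(u_1)$.

Take a map $m\in\M^w_{N,h}$, and replace bubbles by edges until none is left. Then $m$ is an inflation of the resulting \emph{core}. In the triangulation dual to the core, no cycle of length at most $2$ bounds a disc. Indeed, a disc bounded by two edges is a bubble, and so is a disc bounded by a loop, together with the adjacent triangle. These cycles therefore come from non-contractible cycles of length at most $2$ in the dual of $m$. By Theorem~\ref{thm:unif}, and because $\mathbb T_{\lambda(u_1)}$ is a locally finite triangulation of the plane, for at least half of the maps $m$ only $o(h)$ edges lie on such cycles.

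Divide each of these edges into three. Then retriangulate each affected triangle by adding a ring of new vertices, one for each side, and a central vertex. The result is simplicial. Its size exceeds that of the core by $o(h)$, and it determines the core up to $e^{o(h)}$ choices. A core of size $k$ has at most $y(u_1)^k\lambda(u_1)^{-N}$ inflations of size $N$. Hence, for some $n'\le N+o(h)$,
\[S(n',h)\,y(u_1)^{n'}\ge|\M^w_{N,h}|\,\lambda(u_1)^Ne^{o(h)}=h!\,\big(w/A(u_1)\big)^he^{o(h)}.\]
Compare this with \eqref{eq:S}. For every limit point $\rho$ of $n'/h$, the function $-\log A-\rho\log y$ must be minimal at $u_1$. Its derivative vanishes there, so $h/n'\to\zeta(u_1)\vartheta(u_1)>\theta$. Thus $n'<n$ for large $n$, and $S(n,h)\ge S(n',h)$. Letting $u_1$ increase to $u$, we obtain
\[S(n,h)=h!\,\big(w/A(u)\big)^h\,y(u)^{-n}e^{o(n)}.\]
By \eqref{eq:S}, the point $u$ minimizes $-\theta\log A-\log y$. For values of $\theta$ in a compact subset of $(0,1)$, this function tends to $+\infty$ uniformly at both ends of $(0,1/4)$. So the infimum in the statement agrees with the value at $u$ up to $e^{o(n)}$.

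\emph{Local limit.} Apply the random inflation with parameter $u$ to a uniform simplicial map. With high probability its size is $N=\zeta(u)n+o(n)$, so that $h/N\to\vartheta(u)$. Each outcome of such a size has probability
\[\frac{\lambda(u)^N}{y(u)^nS(n,h)}=\frac{e^{o(n)}}{|\M^w_{N,h}|}.\]
By the exponential bound of Theorem~\ref{thm:unif}, the local structure of the inflated map converges in probability to the law of the dual of $\mathbb T_{\lambda(u)}$.

By Lemma~\ref{lem:inj}, the inserted vertices are those that lie in a bubble. By the law of large numbers, the limiting proportion of them in inserted bubbles of size more than $L$ tends to $0$ as $L\to\infty$. So the convergence holds jointly with the set of vertices lying in bubbles, and the components of this set are finite in the limit. The root lies outside this set with probability $1/\zeta(u)>0$. Conditioning on this event and collapsing the components gives the announced limit.
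\end{proof}

\end{document}
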